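\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{The sharp arithmetic transition for interacting quasiperiodic particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N\ge2$ particles in a typical small smooth perturbation of the almost Mathieu potential, with any coupling $\lambda>1$ and any irrational frequency $\alpha$. Free particles pass from singular continuous spectrum to Anderson localization at $\ln\lambda=\beta(\alpha)$. We prove that a typical weak, exponentially decaying interaction, however small, moves this transition to $N\ln\lambda=\beta(\alpha)$. Between the two lines the interaction turns purely singular continuous spectrum into pure point spectrum. We also determine the decay rate of the eigenfunctions, $\ln\lambda-\beta/N$, up to a small error.
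\end{abstract}
\maketitle

\section{Introduction}

Two questions have driven much of the work on localization in quasiperiodic media. One is how the arithmetic of the frequency decides the spectral type. The other is what remains of the one-particle picture when the particles interact. The first now has sharp answers, but they rest on transfer matrices and say nothing about the second. This paper finds the arithmetic transition for a system of interacting particles.

Let $p_j/q_j$ be the convergents of an irrational $\alpha$ and put
$$\beta=\beta(\alpha)=\limsup_{j\to\infty}\frac{\ln q_{j+1}}{q_j}.$$
For almost every $\theta$, the almost Mathieu operator
$$u(n+1)+u(n-1)+2\lambda\cos2\pi(\theta+n\alpha)u(n)$$
has purely singular continuous spectrum if $0<\ln\lambda<\beta$ and Anderson localization if $\ln\lambda>\beta$. After \cite{Ji,AJ}, this was proved by Avila, You and Zhou \cite{AYZ}. Jitomirskaya and Liu \cite{JL} proved the localization for an explicit set of phases and found the exact shape of the eigenfunctions. These have local maxima near the multiples of $q_j$, and their decay rate is $\ln\lambda-\beta$. They conjectured that the picture is universal, with the Lyapunov exponent in place of $\ln\lambda$. The same threshold has since been established for other classes of potentials, for example in \cite{GJ1,JLS}. For Diophantine frequencies, localization in the regime of positive exponents is now known for all analytic potentials \cite{GJ2}.

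Much less is known with interactions. For random potentials, localization of $N$ particles goes back to Chulaevsky and Suhov \cite{CS} and Aizenman and Warzel \cite{AW}; for a linear potential see \cite{DHLV}. Bourgain and Kachkovskiy \cite{BK} proved localization for two quasiperiodic particles at large coupling, after excluding a set of frequencies. We know of no result for interacting particles with $\beta>0$. Interactions are usually expected to weaken localization \cite{Sh,FIK}.

We show that at the arithmetic transition they strengthen it, by a factor of exactly $N$. The reason is as follows. Let $q<Q$ be consecutive denominators. A free particle tunnels over the distance $q$ with amplitude about $\lambda^{-q}$, and its energy changes by about $1/Q$. It escapes if $\lambda^{-q}\gg1/Q$. If an interacting particle tunnels alone, the interaction energy changes too, and that change does not tend to zero as $q\to\infty$. So the only resonance left is the translation of all $N$ particles together. Its amplitude should be $\lambda^{-Nq}$.

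The proof has to overcome three obstacles.

First, the usual induction on the number of particles \cite{CS,AW} uses localization of the subsystems, and here the subsystems may have continuous spectrum. We keep the decomposition into clusters, and run a multiscale analysis in the spirit of \cite{FS}, but we propagate only a resolvent bound at complex energies. This bound passes to tensor sums, and on suitable scales it holds for every irrational $\alpha$.

Second, a sharp threshold allows each small denominator to be counted only once. We follow \cite{AJ,JL} in separating resonant from nonresonant sites, but the resonant configurations are now of two kinds. Those off the diagonal are detuned by the interaction. Those on the diagonal are separated by an exact monotonicity in the center of mass.

Third, Gordon's argument \cite{Go} is not available on $\Z^N$, and the collective amplitude is a sum with cancellations. We bound it from below by isolating, through a mixed derivative, the process in which the particles cross the period one after another.

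Accidental resonances are removed by taking the potential and the interaction to be typical. The use of an infinite-parameter family of sampling functions for this purpose is due to Chulaevsky \cite{Ch}.

\section{Main results}

For $x\in\Z^N$ let $|x|=\sum|x_i|$ and $\diam x=\max|x_i-x_l|$. Put $\one=(1,\dots,1)$ and $\gamma=\ln\lambda>0$. All random coefficients below are independent standard real Gaussians. Let
$$w(\theta)=\sum_{l\ge0}e^{-\ln^2(l+1)}(\xi_l\cos2\pi l\theta+\xi_l'\sin2\pi l\theta),\qquad v(\theta)=2\lambda\cos2\pi\theta+\rho w(\theta).$$
Almost surely $w\in C^\infty(\T)$. Fix $0<\mu<1$ and a finitely supported real function $U_0$, for instance a Hubbard term. The pair potential is
$$U(r)=U_0(r)+e^{-2\mu r}\omega_r,\qquad r\ge0.$$
To include all covariant short range interactions, such as modulated forces and pair hopping, we also let $Z=Y+Y^*$, where
$$Y(x,y)=e^{-2\mu\diam x-(\gamma+4)|x-y|}\,\zeta_{x,y}(\theta+x_1\alpha).$$
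Here $\zeta_{x+\one,y+\one}=\zeta_{x,y}$, and otherwise the real and imaginary parts of the $\zeta_{x,y}$ are independent copies of $w$. For $\kappa\in\{0,1\}$ we study, on $\ell^2(\Z^N)$,
\begin{equation}\label{H}
(Hu)(x)=\sum_{|y-x|=1}u(y)+\sum_{i}v(\theta+x_i\alpha)u(x)+g\sum_{i<l}U(|x_i-x_l|)u(x)+g\kappa(Zu)(x).
\end{equation}

\begin{definition}
A property holds \emph{for typical weak interactions} if, for every $\theta$, almost surely the following is true. For all large $j$ and $\rho=e^{-q_j^2}$, there is $g_0>0$ such that the property holds for Lebesgue almost every $g\in(0,g_0)$.
\end{definition}

In the statements below $N\ge2$, $\lambda>1$, $\alpha$ is irrational, $0<\mu\le\mu_0(N,\lambda,\beta)$, and $C=C(N,\lambda)$.

\begin{theorem}\label{T1}
Let $N\ln\lambda>\beta$ and $\kappa\in\{0,1\}$. For typical weak interactions $H$ has pure point spectrum, and every eigenfunction satisfies
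$$\limsup_{|x|\to\infty}\frac{\ln|u(x)|}{|x|}\le-\Big(\ln\lambda-\frac\beta N\Big)+C\mu.$$
\end{theorem}

Both the threshold and the rate are sharp.

\begin{theorem}\label{T2}
Let $\kappa=1$. For typical weak interactions the following hold.
\begin{enumerate}
\item[i)] If $N\ln\lambda<\beta\le\infty$, then $H$ has purely singular continuous spectrum.
\item[ii)] If $N\ln\lambda>\beta>0$, then every eigenfunction satisfies
$$\limsup_{|x|\to\infty}\frac{\ln|u(x)|}{|x|}\ge-\Big(\ln\lambda-\frac\beta N\Big)-C\mu.$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C1}
Let $\ln\lambda<\beta<N\ln\lambda$ and $\kappa=0$. Almost surely, for large $j$, $\rho=e^{-q_j^2}$ and almost every $\theta$, the spectrum of $H$ is purely singular continuous at $g=0$, while $H$ has Anderson localization for almost every small $g>0$. The same holds for bosons and for fermions.
\end{corollary}

\begin{remark}
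No largeness of $\lambda$ and no Diophantine condition are assumed. The results do concern the limit of weak interaction: the required smallness of $\mu,\rho,g$ depends on $(\lambda,\alpha)$. We make no claim for $\rho=0$, where the symmetries of the cosine create additional resonances \cite{BK}. Theorem \ref{T1} covers ordinary pair potentials, but our proof of Theorem \ref{T2} uses the term $Z$.
\end{remark}

Section \ref{S3} collects the tools. Section \ref{S4} proves decay of Green's functions for all frequencies. Theorem \ref{T1} is proved in Section \ref{S5}, Theorem \ref{T2} in Section \ref{S6}, and the corollary in Section \ref{S7}. The initial scale estimate, which uses standard one-particle theory, is in the Appendix.

\section{Preliminaries}\label{S3}

Constants $C$ depend only on $N$ and $\lambda$. Dependence on other parameters is absorbed by taking the scale large. By the Borel--Cantelli lemma, almost surely there is $C_*<\infty$ with
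$$\|w\|_{C^1}\le C_*,\quad|U(r)|\le C_*e^{-\mu r},\quad|Z(x,y)|+|\partial_\theta Z(x,y)|\le C_*e^{-\mu\diam x-(\gamma+2)|x-y|}.$$
In deterministic estimates we assume $\rho C_*,gC_*\le1$, so that
\begin{equation}\label{ker}
|H(x,y)|+|\partial_\theta H(x,y)|\le Ce^{-(\gamma+2)|x-y|}.
\end{equation}
Probabilities are never conditioned on this assumption.

For $n<N$, the operator $H$ on $\ell^2(\Z^n)$ is given by \eqref{H} without $Z$. We write $H_\Lambda$ for the restriction to $\Lambda\subset\Z^n$ and $G_\Lambda=(H_\Lambda-z)^{-1}$. Translating $\Lambda$ by $\one$ is the same as adding $\alpha$ to $\theta$. A \emph{box} is a product of intervals, $B_r(x)=\{y:|y-x|_\infty\le r\}$, and an \emph{$\ell$-box} is a box contained in some $B_\ell(x)$.

The Neumann series gives two facts. There is $C_1$ such that $|G_\Lambda(x,y)|\le e^{-\gamma|x-y|}$ for $|z|\ge C_1$. Also, if $|G_\Lambda(x,y)|\le e^{s-m|x-y|}$, $|P(x,y)|\le\delta e^{-m|x-y|}$ and $\delta|\Lambda|^2e^s\le\frac12$, then
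\begin{equation}\label{pert}
|(H_\Lambda+P-z)^{-1}(x,y)-G_\Lambda(x,y)|\le2\delta|\Lambda|^2e^{2s-m|x-y|}.
\end{equation}

Let $\Sigma$, $A_n(\theta,E)$ and $L(E)$ be the spectrum, transfer matrices and Lyapunov exponent of the almost Mathieu operator. The function $L$ is continuous, $L\ge\gamma$, and $L=\gamma$ on $\Sigma$ \cite{BJ}. By unique ergodicity \cite{Fu} and compactness,
\begin{equation}\label{upper}
\|A_n(\theta,E)\|\le C_\epsilon e^{(L(E)+\epsilon)n}\qquad(|E|\le C_1).
\end{equation}
Splitting the product into long blocks shows that such a bound persists when the energy and the potential are changed by at most some $\epsilon'>0$ in the supremum norm.

\subsection*{Arithmetic}
Let $p/q$ be a convergent and $Q$ the next denominator. Then $\frac1{2Q}\le\|q\alpha\|\le\frac1Q$, and
\begin{equation}\label{sep}
\|n\alpha\|\ge\tfrac1{2Q}\quad(0<|n|<Q),\qquad\|n\alpha\|\ge\tfrac1{2q}\quad(|n|\le Q/2,\ q\nmid n).
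\end{equation}

\begin{lemma}\label{hits}
Let $I$ be an interval of length at most $Q/2$ and $J\subset\T$ an arc with $|J|<1/(2q)$. The integers $n\in I$ with $\theta+n\alpha\in J$ lie in an interval of length $2qQ|J|$.
\end{lemma}
\begin{proof}
By \eqref{sep} two of them differ by some $kq$, and $\|kq\alpha\|=|k|\|q\alpha\|\ge|k|/(2Q)$.
\end{proof}

\begin{lemma}\label{red}
Let $\Omega\subset\Z^n$ and $k\in\Z^n$ with $q|k|_\infty\le CX$. Suppose that $|x_i-x_l|\ge q/2$ on $\Omega$ and on $\Omega+qk$ whenever $k_i\ne k_l$. Then, after translation,
$$\|H_\Omega-H_{\Omega+qk}\|\le C\big(X/(qQ)+e^{-\mu q/2}\big).$$
If $\ell\le q$, every $\ell$-box in $B_{CX}(0)$ can be moved into $B_{Cq}(0)$ in this way.
\end{lemma}
\begin{proof}
All phases change by at most $|k|_\infty/Q$. If the $k_i$ are not all equal, then $Z$ and the pair terms that change are $O(e^{-\mu q/2})$ on both sets. For the last claim, consider the union of the coordinate intervals of the box. Shorten each gap longer than $2q$, by a multiple of $q$, to a length in $(q,2q]$. Then translate by a multiple of $q\one$.
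\end{proof}

\subsection*{Variation of the parameters}
Let $\Xi$ be the vector of all Gaussian coefficients, and let $f_1,\dots,f_J\in\ell^2$ be linearly independent. Then $\Xi=\Xi^\perp+\sum s_if_i$, where $(s_i)$ is independent of $\Xi^\perp$. The density of $(s_i)$ is at most the square root of the Gram determinant, hence at most $\prod\|f_i\|$. We call conditioning on $\Xi^\perp$ \emph{varying along} the $f_i$. The direction that adds a function $f$ to $w$ has norm $\|f\|_*$, with $\|f\|_*^2\le C\sum e^{2\ln^2(|l|+1)}|\hat f(l)|^2$.

\begin{lemma}\label{bump}
If $X_0,X_1\subset\T$ are at distance at least $\delta\in(0,\frac12]$, there is $0\le f\le1$ with $f=0$ on $X_0$, $f=1$ on $X_1$ and $\|f\|_*\le e^{C\ln^2\delta}$. For $q\ge2$ there is $f$ with $\|f\|_*\le e^{C\ln^2q}$ and $f(\theta+k/q+t)=t$ for $k\in\Z$, $|t|\le1/(4q)$.
\end{lemma}
\begin{proof}
Take an even probability density supported in $[-\delta/4,\delta/4]$ with Fourier coefficients $O(e^{-c\sqrt{\delta|l|}})$. Its convolution with a function bounded by $1$ has norm at most $e^{C\ln^2\delta}$; split the sum at $|l|=\delta^{-2}$. Apply this to the indicator of the $\delta/2$-neighborhood of $X_1$, and, with $\delta=1/q$, to a sawtooth.
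\end{proof}

\begin{lemma}\label{weg}
Suppose that varying along a direction of norm $K$ adds $sF$ to $H$, where $F$ is a real function on $\Z^N$. If $\min_{\Omega}F-\max_{\Omega'}F\ge b>0$, then
$$\mathbb P\big(\dist(\sigma(H_\Omega),\sigma(H_{\Omega'}))\le\eta\big)\le2\eta K|\Omega||\Omega'|/b.$$
\end{lemma}
\begin{proof}
By the min-max principle, each difference of ordered eigenvalues increases in $s$ at rate at least $b$.
\end{proof}

\subsection*{A maximum principle}
Let $0<m\le\gamma$. A point $x\in\Lambda$ is \emph{$m$-regular} in $\Lambda$ if there is a finite set $B$ with $x\in B\subset\Lambda$ and
$$\sum_{y\in B,\ y'\in\Lambda\setminus B}|G_B(x,y)||H(y,y')|e^{m|x-y'|}\le\tfrac12.$$
By \eqref{ker}, if $B\supset\Lambda\cap B_r(x)$ and $|G_B(x,y)|\le e^{s-m|x-y|}$, then $x$ is $(m-\epsilon)$-regular provided
\begin{equation}\label{reg}
\epsilon r\ge s+\ln|B|+C.
\end{equation}

Let $\mathcal B\subset\Lambda$ be a finite set of \emph{bad points} and let $D\in\mathbb N$. The \emph{wells} $\Omega_i$ are the connected components of $\{x\in\Z^n:\dist(x,\mathcal B)\le D\}$. Let $d$ be the largest pseudometric with $d(x,y)\le|x-y|$ that vanishes on each $\Omega_i\times\Omega_i$. In particular $d(x,y)\ge|x-y|-\sum\diam\Omega_i$.

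\begin{lemma}\label{max}
Suppose $\|G_{\Omega_i\cap\Lambda}\|\le e^t$ and $mD\ge t+\ln|\Omega_i|+C$ for all $i$.
\begin{enumerate}
\item[i)] Let $f$ be polynomially bounded and let $T\subset\Lambda$ be finite. Suppose each $x\in T$ is bad or $m$-regular, and $(H_\Lambda-z)f$ vanishes on its well or on its set $B$, respectively. Then
$$|f(x)|\le e^{mD}\sup_{y\in\Lambda\setminus T}|f(y)|e^{-md(x,y)}\qquad(x\in\Lambda).$$
\item[ii)] Suppose $\Lambda$ is finite, $\|G_\Lambda\|\le e^t$, and every point of $\Lambda\setminus\mathcal B$ is $m$-regular with $\diam B\le r$. Then $|G_\Lambda(x,y)|\le e^{t+m(D+r)-md(x,y)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $x^0$ and put $\varphi(x)=d(x^0,x)+(D-\dist(x,\mathcal B))_+$. If the second term differs at two neighboring sites, they lie in the same well and the first term is the same at both. So $\varphi$ is $1$-Lipschitz. Let $F=|f|e^{-m\varphi}$, a bounded function.

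At a regular $x\in T$, the identity
\begin{equation}\label{poisson}
f(x)=-\sum_{y\in B,\ y'\in\Lambda\setminus B}G_B(x,y)H(y,y')f(y')
\end{equation}
gives $F(x)\le\frac12\sup F$. At a bad $x\in T$ with well $\Omega$, use \eqref{poisson} with $B=\Omega\cap\Lambda$. On a shortest lattice path from $y$ to $y'$, the last point in $\Omega$ has $\varphi=\varphi(x)-D$. Hence $\varphi(y')\le\varphi(x)-D+|y-y'|$, and $F(x)\le C|\Omega|e^{t-mD}\sup F\le\frac12\sup F$. Thus $\sup F=\sup_{\Lambda\setminus T}F$, which is i).

For ii), take $f=G_\Lambda(\cdot,y)$ and let $T$ consist of the points whose well or set $B$ misses $y$. All other points are within $d$-distance $r$ of $y$.
\end{proof}

\section{Decay of Green's functions for all frequencies}\label{S4}

Fix $A\ge4$. For a large integer $\ell$ put
$$\tau=\ln\ell,\qquad t_{N+1}=\tau^A,\qquad t_n=t_{n+1}^4\quad(0\le n\le N),\qquad\eta=e^{-2t_0}.$$
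All $t_n$ are powers of $\ln\ell$. Let $q$ be the largest denominator not exceeding $\ell^{2N+3}$, and $Q$ the next one. We distinguish two cases and define the next scale $\ell^+$:
\begin{itemize}
\item $\ell$ is \emph{nonresonant} if $Q\le e^{4t_1}$; then $\ell^+=\ell^{2N+1}$;
\item $\ell$ is \emph{resonant} if $Q>e^{4t_1}$; then $\ell^+=\lfloor Qe^{-\tau^A}\rfloor$.
\end{itemize}
In both cases
\begin{equation}\label{inv}
\ell^2\ell^+\le Q\le e^{t_1(\ell^+)}.
\end{equation}

We say that $\cP(n,\ell,m,s)$ holds if
$$|G_\Lambda(x,y)|\le e^{s-m|x-y|}$$
for all $\theta$, all $\ell$-boxes $\Lambda\subset\Z^n$ and all $z$ with $|\Im z|\ge n\eta$. Here $s\ge0$ and $m\le\gamma$.

\begin{lemma}\label{cons}
\begin{enumerate}
\item[i)] Suppose $\cP(n_i,\ell,m,s)$ holds and $\Lambda_i\subset\Z^{n_i}$ are $\ell$-boxes, $i=1,2$. For $|\Im z|\ge(n_1+n_2)\eta$, the Green's function of $H_{\Lambda_1}\otimes1+1\otimes H_{\Lambda_2}$ is bounded by $Ce^{2s-m|x-y|}$.
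\item[ii)] Suppose $\cP(n,\ell,m,s)$ holds, $\Lambda$ is an $\ell$-box and $\dist(z,\sigma(H_\Lambda))\ge e^{-t_0}$. Then $|G_\Lambda(x,y)|\le e^{s+1-m|x-y|}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The resolvent in i) equals
$$-\frac1{2\pi i}\oint(H_{\Lambda_1}-z')^{-1}\otimes(H_{\Lambda_2}-(z-z'))^{-1}\,dz',$$
taken over the rectangle with vertices $\pm C_1\pm in_1\eta$. On it both factors obey the assumed bound.

For ii), average the subharmonic function $\ln|G_\Lambda(x,y)|$ over the circle of radius $e^{-t_0}/2$ about $z$. The part with $|\Im z'|<n\eta$ has relative length at most $Ce^{-t_0/2}$. There the function exceeds $s-m|x-y|$ by at most $t_0+C\ell$.
\end{proof}

For a box $\Lambda$ and $\phi\in\T$, the \emph{phase set} of $(\Lambda,\phi)$ is $\{\phi+x_i\alpha:x\in\Lambda,\ i\le n\}$. It has at most $C\ell$ points. Put $\delta_t=1/\lceil e^{t^{1/3}}\rceil$.

\begin{lemma}\label{sparse}
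Almost surely the following holds for all large $\ell$, all $\theta,E$, $g\in[0,1]$, $\rho\in[e^{-\tau^3},1]$, $n\le N$ and $t\in\{t_0,\dots,t_N\}$. Let $\Lambda_1,\dots,\Lambda_5\subset B_{\ell^{2N+4}}(0)$ be $\ell$-boxes in $\Z^n$, and let $\phi_i\in\delta_t\Z/\Z$. If the five phase sets are mutually $\delta_t$-separated, then
$$\dist(E,\sigma(H_{\Lambda_i}(\theta+\phi_i)))>3e^{-t}\quad\text{for some }i.$$
Moreover, for each such box $\Lambda$,
\begin{equation}\label{meas}
\operatorname{mes}\{\theta:\dist(E,\sigma(H_\Lambda(\theta)))\le3e^{-t}\}\le C\ell^2\delta_t.
\end{equation}
\end{lemma}
\begin{proof}
Eventually $C_*\le\ell$. It is then enough to prove the first claim with $4e^{-t}$ for $(\theta,E,g,\rho)$ in a net of $\ell^Ce^{4t}$ points. Fix such a point and the five pairs. By Lemma \ref{bump}, choose $f_i$ equal to $1$ on the $i$-th phase set shifted by $\theta$, and to $0$ on the other four. Varying along the $f_i$ adds the constant $n\rho s_i$ to the $i$-th operator. So all five distances are at most $4e^{-t}$ with probability at most $e^{-5t+Ct^{2/3}}$. There are at most $e^{Ct^{1/3}}$ choices of the pairs. The total probability is at most $e^{-t/2}$, which is summable in $\ell$.

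For fixed $\Lambda$, each $\phi$ fails to be separated from at most $C\ell^2$ others. Hence the set in \eqref{meas} meets each coset of $\delta_t\Z/\Z$ in at most $C\ell^2$ points. Integrate over the cosets.
\end{proof}

\begin{lemma}\label{step}
Let $\ell$ be large and satisfy Lemma \ref{sparse}, and let $\rho\ge e^{-\tau^3}$. Suppose some denominator lies in $[\ell,e^{t_1}]$. Let $\epsilon\ge\ell^{-1/2}$ and $m-2N\epsilon\ge\gamma/2$. If $\cP(n,\ell,m,\epsilon\ell)$ holds for all $n\le N$, then so does $\cP(n,\ell^+,m-2N\epsilon,\ell^+/\ell)$.
\end{lemma}
\begin{proof}
For $0\le n\le N$ let $m_n=m-2n\epsilon$. Let $s_n=\ell^{2n}$ in the nonresonant case and $s_n=Qe^{-2t_{n+1}}$ in the resonant case. Put $r_n=\lceil\ell s_{n-1}\rceil$. Since $s_N\le\ell^+/\ell$, it suffices to prove $\cP(n,\ell^+,m_n,s_n)$ by induction on $n\ge1$.

Let $\Lambda\subset\Z^n$ be an $\ell^+$-box, $|\Im z|\ge n\eta(\ell^+)$ and $E=\Re z$. Changing $\theta$, we may assume $|x_1|\le\ell^+$ on $\Lambda$. Two kinds of points $x$ are $m_n$-regular.

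Suppose $\diam x>3Nr_n$. Then on $B=\Lambda\cap B_{r_n}(x)$ the particles split into two groups at distance at least $r_n$. So $H_B$ is a tensor sum, up to a kernel bounded by $Ce^{-\mu r_n-\gamma|x-y|}$. The induction hypothesis, Lemma \ref{cons} i) and \eqref{pert} give $|G_B(x,y)|\le Ce^{2s_{n-1}-m_{n-1}|x-y|}$, and \eqref{reg} applies.

Suppose instead that $B=\Lambda\cap B_\ell(x)$ has $\dist(E,\sigma(H_B))\ge e^{-t_0}$. Then Lemma \ref{cons} ii) and \eqref{reg} show that $x$ is $(m-2\epsilon)$-regular.

Call all other points bad and take $D=r_n$. Every resolvent is bounded by $e^{2t_0(\ell^+)}$, and $t_0(\ell^+)=o(r_1)$. By Lemma \ref{max} ii),
$$|G_\Lambda(x,y)|\le\exp\Big(Cr_n+\gamma\sum\diam\Omega_i-m_n|x-y|\Big).$$
As $r_n=o(s_n)$, it remains to show that $\sum\diam\Omega_i=o(s_n)$.

\emph{Nonresonant case.} Suppose five bad points have first coordinates more than $Cr_n$ apart. By \eqref{sep} their boxes have phase sets separated by $1/(2Q)\ge\delta_{t_0}$. This contradicts Lemma \ref{sparse}. So four cubes of side $Cr_n$ cover the bad points, and $\sum\diam\Omega_i\le Cr_n$.

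\emph{Resonant case.} The assumption on denominators gives $q\ge\ell$. Let $x$ be bad, with box $B$. Lemma \ref{red} moves $B-x_1\one\subset B_{Cr_n}(0)$ to a box $B'\subset B_{Cq}(0)$, with an error at most $e^{-t_n}$. Hence $\theta+x_1\alpha$ belongs to
$$\{\theta':\dist(E,\sigma(H_{B'}(\theta')))\le2e^{-t_n}\}.$$
The $e^{-t_n}/C$-neighborhood of this set lies in the set \eqref{meas} with $t=t_n$. So it is covered by $C\ell^2\delta_{t_n}e^{t_n}$ arcs of length $e^{-t_n}$. There are at most $\ell^C$ boxes $B'$. By Lemma \ref{hits}, and since $r_n\le qQe^{-t_n}$, the wells are covered by $\ell^C\delta_{t_n}e^{t_n}$ cubes of side $CqQe^{-t_n}$. Therefore
$$\sum\diam\Omega_i\le\ell^CQ\exp(-t_{n+1}^{4/3})=o(s_n).\qedhere$$
\end{proof}

\begin{theorem}\label{green}
Let $\alpha$ be any irrational number and $\varepsilon>0$. There are deterministic scales $\ell_0=\ell_0(j)$, $\ell_{k+1}=\ell_k^+$, with the following property. Almost surely, for large $j$, $\rho=e^{-q_j^2}$ and all small $g\ge0$, the statement $\cP(N,\ell_k,\gamma-\varepsilon,\ell_k/\ell_{k-1})$ holds for all $k\ge1$.
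\end{theorem}
\begin{proof}
Start from Lemma \ref{init} with $\epsilon\ll\varepsilon$, and iterate Lemma \ref{step}, using \eqref{inv}. At step $k\ge1$ take $\epsilon=1/\ell_{k-1}$. The total loss of rate is at most $C\epsilon+C/\ell_0$.
\end{proof}

By \eqref{inv}, if $\ell_k$ is resonant then $Q(\ell_k)>Q(\ell_{k-1})$, so
\begin{equation}\label{qlarge}
q(\ell_k)\ge Q(\ell_{k-1})\ge\ell_{k-1}^2\ell_k.
\end{equation}
Thus $\ell=o(q)$ and $\ln q\le C\tau$ at resonant scales.

\section{Localization. Proof of Theorem \ref{T1}}\label{S5}

If $\beta<N\gamma$, put $A_0=2(\beta+1)/\mu^2$ and $A=3A_0+2$. Otherwise put $A=4$. Apply Theorem \ref{green} with $\varepsilon=\mu^3$ and set $m=\gamma-2\mu^3$. From now on $\ell=\ell_k$ with $k$ large, and $X=\ell\ell^+\le Q/\ell$. Lemma \ref{cons} ii) and \eqref{reg} give:
\begin{itemize}
\item[(R)] If $B=\Lambda\cap B_\ell(x)$ is a box and $\dist(E,\sigma(H_B))\ge e^{-t_0}$, then $x$ is $m$-regular in $\Lambda$ at $z=E$.
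\end{itemize}

We fix $\theta$, $j$ and $g>0$. The events excluded below have summable probabilities, so almost surely they fail to occur for large $k$. Fubini's theorem in $g$ then gives the results for typical weak interactions.

Let $u$ be a polynomially bounded solution of $Hu=Eu$, and fix $a$ with $u(a)\ne0$. By Shnol's theorem (see \cite{Ha} for long range operators), such $E$ carry the spectral measures. The required largeness of $k$ may depend on $u$.

\subsection*{Nonresonant configurations}

\begin{lemma}\label{nonres}
We have $\dist(E,\sigma(H_{B_\ell(0)}))\le e^{-t_0}$, and $H$ has no absolutely continuous spectrum. Every $x\in B_X(0)$ is $m$-regular, with $B=B_\ell(x)$, except possibly
\begin{itemize}
\item $x\in B_{2\ell}(0)$, if $\ell$ is nonresonant;
\item $x\in B_{2\ell}(c)$ with $c\in q\Z^N$, if $\ell$ is resonant.
\end{itemize}
\end{lemma}
\begin{proof}
If the first inequality failed for infinitely many $k$, Lemma \ref{cons} ii) and \eqref{poisson} would give $u(a)=0$. The energies that satisfy it for all large $k$ form a Lebesgue null set, so the spectral measures are singular. This part also applies to $g=0$.

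Let $\ell$ be nonresonant and $|x_i|>2\ell$. By \eqref{sep} and Lemma \ref{bump}, choose $f$ with $f(\theta+n\alpha)=1$ for $|n|\le\ell$, $f(\theta+n\alpha)=0$ for $|n-x_i|\le\ell$, and $\|f\|_*\le e^{Ct_1^2}$. Lemma \ref{weg} applies to $B_\ell(0)$ and $B_\ell(x)$ with $b=\rho$. Their spectra are within $2e^{-t_0}$ for some $x$ with probability at most $e^{-t_0/2}$. Otherwise (R) applies.

Let $\ell$ be resonant and $\dist(x_i,q\Z)>2\ell$. By Lemma \ref{red} we may replace $x$ by a congruent point modulo $q$ in $B_{Cq}(0)$, with an error $Ce^{-\tau^A}$. Now $f$ can be chosen with $\|f\|_*\le e^{C\tau^2}$. Outside probability $e^{-\tau^3/2}$ the two spectra are $e^{-\tau^3}$-separated for all such points, and (R) applies again.
\end{proof}

Lemma \ref{max} i), with no bad points, now gives
\begin{equation}\label{near}
|u(x)|\le e^{-(\gamma-C\mu)|x|}\quad\text{for}\quad\frac\ell\mu\le|x|\le
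\begin{cases}X/10,&\ell\text{ nonresonant},\\ q/4,&\ell\text{ resonant}.\end{cases}
\end{equation}
So far $\beta$ was arbitrary. We also record that, by \eqref{ker}, if $0<\nu\le\gamma$, $R$ is large and $|u(x)|\le e^{-\nu|x|}$ for $R<|x|\le2NR$, then
\begin{equation}\label{trunc}
\|(H_{B_R(0)}-E)u|_{B_R(0)}\|\le e^{-2\nu R/3},\qquad\dist(E,\sigma(H_{B_R(0)}))\le e^{-\nu R/2}.
\end{equation}

\subsection*{Resonant configurations}
In the rest of this section $\beta<N\gamma$ and $\ell$ is resonant, so $Q\le e^{(\beta+\mu)q}$. Put
$$r=\lfloor\mu q\rfloor,\qquad D=\lfloor r/2\rfloor,\qquad\cO_i=\{x:|x-iq\one|\le Nq/2-1\}.$$
We apply Lemma \ref{max} in $\Z^N$ and in each $\cO_i$. The bad points in $\Z^N$ are those of the cubes $B_{2\ell}(c)$ with $c\in q\Z^N\setminus q\Z\one$, within the range considered. The bad points in $\cO_i$ are those of the same cubes, together with all $x$ such that $B_\ell(x)\not\subset\cO_i$. Let $\mathcal W$ be the family of the resulting wells in $B_{2X}(0)$, intersected with $\cO_i$ in the second case. Its members are deterministic, have at most $q^C$ points, and miss every cube $B_r(iq\one)$.

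The next lemma is the only place in this section where the interaction is used.

\begin{lemma}\label{offdiag}
For every integer $R\in[\tau^3,r]$ and every $\Omega\in\mathcal W$ contained in $B_{2e^{\mu R}}(0)$,
$$\dist(\sigma(H_{B_R(0)}),\sigma(H_\Omega))\ge e^{-(N+5)\mu R}.$$
\end{lemma}
\begin{proof}
Choose $0\le f\le1$ with $f(\theta+n\alpha)=1$ for $|n|\le R$, and $f(\theta+n\alpha)=0$ for $|n|\le Q/4$, $\dist(n,q\Z)>R$. Vary along the direction that adds $f$ to $v$ and $1_{[0,2R]}$ to $gU$. Its norm is at most $e^{4\mu R+C\tau^2}$, and
$$F(x)=\sum_if(\theta+x_i\alpha)+\#\{i<l:|x_i-x_l|\le2R\}.$$
On $B_R(0)$ we have $F=N+\binom N2$. At $x\in\Omega$, either some particle is farther than $R$ from $q\Z$, or two particles are near different multiples of $q$. In both cases $F(x)\le N+\binom N2-1$. Apply Lemma \ref{weg} to the at most $q^Ce^{N\mu R}$ sets $\Omega$. The probability of failure is at most $e^{-\mu R+C\tau^2}$, which is summable over $R$ and $k$.
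\end{proof}

\begin{lemma}\label{diag}
For $0<|i|\le X/q$ we have $\dist(\sigma(H_{\cO_0}),\sigma(H_{\cO_i}))\ge2e^{-\tau^3}/Q$.
\end{lemma}
\begin{proof}
Vary along the second function of Lemma \ref{bump}. On $B_{Q/4}(0)$ this gives
$$F(x)=\rho(\alpha-p/q)(x_1+\dots+x_N).$$
The ranges of $x_1+\dots+x_N$ on $\cO_0$ and $\cO_i$ are at distance at least $Nq(|i|-1)+2\ge|i|$. So Lemma \ref{weg} applies with $b=\rho|i|/(2qQ)$. Summing over $i$, the probability of failure is at most $e^{-\tau^3+C\tau^2}\ln Q\le e^{-\tau^3/2}$.
\end{proof}

\begin{lemma}\label{decay}
Let $10Nq\le X'\le X$. Suppose $\|G_\Omega(E)\|\le e^{(N+6)\mu r}$ for all $\Omega\in\mathcal W$ contained in $B_{2X'}(0)$. Then
\begin{equation}\label{goal}
|u(x)|\le e^{-\nu|x|},\qquad\nu=\gamma-\beta/N-C\mu,
\end{equation}
for $\ell/\mu\le|x|\le X'/10$.
\end{lemma}
\begin{proof}
For small $\mu$ the hypothesis of Lemma \ref{max} holds. Let
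$$\cS=\bigcup_iB_{2\ell}(iq\one)\cup\{y:|y|_\infty>X'\}.$$
The wells in $\Z^N$ have diameter at most $C\mu q$ and are $q/2$-separated. Hence $d(x,y)\ge(1-C\mu)|x-y|-C\mu q$. With $m_1=\gamma-C\mu$, Lemmas \ref{max} and \ref{nonres} give, for all $x$,
\begin{equation}\label{toS}
|u(x)|\le e^{C\mu q}\sup_{y\in\cS}|u(y)|e^{-m_1|x-y|}.
\end{equation}

Let $c=iq\one$ with $|i|q\le X'/2$, let $x\in B_{2\ell}(c)$, and suppose $E\notin\sigma(H_{\cO_i})$. On the wells of $\cO_i$, the values of $|\cdot-c|$ lie in at most $C$ intervals of length $C\mu q$. So there $d(c,y)\ge|y-c|-C\mu q$. Lemma \ref{max} i), applied to $G_{\cO_i}(\cdot,x)$ with $T=\cO_i\setminus B_{3\ell}(c)$, gives
$$|G_{\cO_i}(x,y)|\le\|G_{\cO_i}\|e^{C\mu q-\gamma|y-c|}.$$
By \eqref{poisson},
$$|u(x)|\le\|G_{\cO_i}\|e^{C\mu q}\sum_{y'\notin\cO_i}e^{-\gamma|y'-c|}|u(y')|.$$
Insert \eqref{toS}. For $y'\notin\cO_i$ and $y\in\cS$ we have $|y'-c|+|y'-y|\ge\max(|y-c|,Nq)-C\ell$. Therefore
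\begin{equation}\label{core}
|u(x)|\le\|G_{\cO_i}\|e^{C\mu q}\sup_{y\in\cS}|u(y)|e^{-m_1\max(|y-c|,Nq)}.
\end{equation}

Take first $i=0$ and $x=a$. We get
$$\dist(E,\sigma(H_{\cO_0}))\le e^{-(N\gamma-C\mu)q}\le e^{-\tau^3}/Q,$$
since $N\gamma>\beta$. By Lemma \ref{diag}, $\|G_{\cO_i}\|\le Qe^{\tau^3}\le e^{(\beta+2\mu)q}$ for $i\ne0$.

Now fix $x^0$ with $q/4\le|x^0|\le X'/10$. Put $\nu_1=m_1-\beta/N-C'\mu>0$ and $\Phi(y)=|u(y)|e^{-\nu_1|y-x^0|}$. If $C'$ is large enough, \eqref{core} gives $\Phi\le\frac12\sup_{\cS}\Phi$ on $B_{2\ell}(iq\one)$ for $0<|i|q\le X'/2$. So only $y\in B_{2\ell}(0)$ and $|y|\ge X'/2$ contribute to $\sup_{\cS}\Phi$, and this supremum is at most $e^{C\ell-\nu_1|x^0|}$. By \eqref{toS}, the bound \eqref{goal} holds at $x^0$. For $|x|\le q/4$ it follows from \eqref{near}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $\mu$ so small that $\nu>2(N+6)\mu$. We apply Lemma \ref{decay} twice.

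First take $R=r$. By \eqref{near}, \eqref{trunc} and Lemma \ref{offdiag}, the hypothesis of Lemma \ref{decay} holds with $X'=\min(X,e^{\mu r})$. Note that $X/10\ge\ell^+/\mu$ at every scale. Together with \eqref{near}, this proves \eqref{goal} for all large $|x|$ outside the intervals $[e^{\mu^2q/2},Q]$ attached to the resonant scales. Call these intervals gaps. A gap that starts at $b$ ends before $b^{A_0}$. By \eqref{qlarge}, a gap that ends at $Q$ is followed by a gap-free interval $(Q,2NQ]$.

Now fix a large resonant scale. If $(R,2NR]$ misses all gaps for $R=\lceil\tau^3\rceil$, keep this $R$. Otherwise let $R$ be the right end of a gap that it meets. In both cases $\tau^3\le R\le\tau^{A-1}$, and \eqref{goal} holds for $R<|x|\le2NR$. By \eqref{trunc} and Lemma \ref{offdiag},
$$\dist(E,\sigma(H_\Omega))\ge\tfrac12e^{-(N+5)\mu R}$$
for all $\Omega\in\mathcal W$ contained in $B_{Cq}(0)$.

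Every other member of $\mathcal W$ reduces to one of these by Lemma \ref{red}. A well of $\cO_i$ is moved to a well of $\cO_0$. The well around $c\in q\Z^N$ is moved to the well around a point of $q\{1,\dots,N\}^N$ with the same equalities between coordinates. The error is $Ce^{-\tau^A}$, which is negligible because $R\le\tau^{A-1}$. So Lemma \ref{decay} applies with $X'=X$.

Thus \eqref{goal} holds for all large $|x|$. Every polynomially bounded solution decays exponentially, so the spectrum is pure point.
\end{proof}

\section{Lower bounds on the collective hopping. Proof of Theorem \ref{T2}}\label{S6}

Let $\kappa=1$ and $\beta_0=\min(\beta,2N\gamma)>0$, with $\mu\ll\beta_0$. We consider only the resonant scales with
\begin{equation}\label{liou}
Q\ge e^{(\beta_0-\mu)q}.
\end{equation}
There are infinitely many of them. Indeed, let $q<Q$ be large consecutive denominators satisfying \eqref{liou}, and let $k$ be the first index with $\ell_k^{2N+3}\ge q$. Then $\ell_k\le Q(\ell_{k-1})\le q$. Hence $Q>\ell_k^{2N+3}$, so $q(\ell_k)=q$ and $\ell_k$ is resonant.

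Let $\tilde H$ be $H$ with $\alpha$ replaced by $p/q$. It commutes with translation by $q\one$, and
\begin{equation}\label{per}
|H(x,y)-\tilde H(x,y)|\le CQ^{-1}e^{-(\gamma+1)|x-y|}\qquad(|y|\le Cq).
\end{equation}
Fix $a\in\Z^N$ and put
$$a^i=a+iq\one,\qquad\cD=B_{10Nq}(0)\setminus\{a^i:i\in\Z\},\qquad G=(\tilde H_{\cD}-E)^{-1}.$$
Define
$$\psi=\delta_a-G1_{\cD}\tilde H\delta_a,\qquad h_i=\big((\tilde H-E)\psi\big)(a^i).$$
Then $(\tilde H-E)\psi=0$ on $\cD$. The amplitude for all particles to move by $q$ is
\begin{equation}\label{h1}
\overline{h_1}=\tilde H(a,a^1)-\sum_{x,y\in\cD}\tilde H(a,x)G(x,y)\tilde H(y,a^1).
\end{equation}

The bad points of $\cD$ are those $x$ with $B_\ell(x)\not\subset\cD$, and we take $D=\ell$. Let $\mathcal F$ consist of $\cD$, the intersections of the wells with $\cD$, and all boxes contained in $\cD$. It has at most $\ell^C$ members.

Let $r=\lfloor\mu q\rfloor$ and $c^i=q(e_1+\dots+e_i)$ for $0\le i\le N$. A \emph{route} is a sequence of pairs $(x^i,y^i)$, $0\le i\le N$, with $x^i,y^i\in B_{5Nr}(c^i)$, where $x^0=a$, $y^N=a^1$, and all other points lie in $\cD$. Regard the entries $g\tilde Y(x,y)$, modulo translation by $q\one$, as independent complex variables. Let $\partial_i$ be the holomorphic derivative in $g\tilde Y(x^i,y^i)$, so that
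$$\partial_i\tilde H=\sum_{l\in\Z}|x^i+lq\one\rangle\langle y^i+lq\one|.$$

For a large constant $C_2$, call $E$ \emph{good} if
\begin{itemize}
\item[(G1)] $\dist(E,\sigma(\tilde H_\Omega))\ge2e^{-\tau^3}$ for all $\Omega\in\mathcal F$;
\item[(G2)] $|\partial_0\cdots\partial_N\overline{h_1}|\le e^{C_2\mu q}|h_1|$ for all routes.
\end{itemize}
Put $\Delta=e^{-c_0q}$, where $c_0=\min(\beta_0/2,\gamma/(20N))$.

\begin{lemma}\label{good}
Almost surely, for every $a$, every eigenfunction $u\in\ell^2$ with $u(a)\ne0$, and all large scales \eqref{liou}, the eigenvalue is within $\Delta$ of a good energy.
\end{lemma}
\begin{proof}
Fix first an energy $E_*$. Varying $w$ by a constant shows that (G1) fails with probability at most $\ell^Ce^{-\tau^3}$.

For (G2), note that the weight of $\tilde Y(x^i,y^i)$ is at least $e^{-C\mu q}$. Vary along a function equal to $1$ at one point of $\theta+\Z/q$ and to $0$ at the others. This changes only the real part, or only the imaginary part, of the $i$-th variable, and the resulting density is at most $K=e^{C\mu q}$. Each variable occurs in at most $C$ of the matrix entries in \eqref{h1}. So $\overline{h_1}$ and its derivatives of order at most $N$ are rational functions of degree at most $C$ in each real variable. For such a function $R$, the formula for $R'/R$ in terms of zeros and poles gives
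$$\operatorname{mes}\{|R'|>M|R|\}\le C/M.$$
Apply this with $M=Ke^{\tau^3}$ to $\overline{h_1}$, $\partial_0\overline{h_1}$, and so on, and sum over the at most $\ell^C$ routes. Altogether $E_*$ fails to be good with probability at most $\ell^Ce^{-\tau^3}$.

Let $B=B_{\lfloor q/(8N)\rfloor}(0)$. Call $E_*$ \emph{occupied} if
$$\langle\delta_a,1_{[E_*-2\Delta,E_*+2\Delta]}(\tilde H_B)\delta_a\rangle\ge1/q.$$
Vary the diagonal entry $\tilde H(a,a)$, and with it the entries at all $a^i$, as above. Its density is at most $e^{C\tau^2}$. This does not affect (G1) or (G2), and it is a rank one perturbation of $\tilde H_B$. By spectral averaging \cite{SW}, the integral of the displayed quantity over the entry equals $4\Delta$. So $E_*$ is occupied and not good with probability at most $\Delta e^{-\tau^3+C\tau^2}$. Sum over $E_*\in\Delta\Z\cap[-C_1,C_1]$. Almost surely, at all large scales, every occupied point of this grid is good.

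Finally let $Hu=Eu$. By \eqref{near}, \eqref{trunc} and \eqref{per}, $\|(\tilde H_B-E)u|_B\|=o(\Delta)$. Hence
$$\|1_{[E-\Delta,E+\Delta]}(\tilde H_B)\delta_a\|\ge|u(a)|/\|u\|-o(1),$$
and the grid point nearest to $E$ is occupied.
\end{proof}

\begin{theorem}\label{hop}
Let $E\in\sigma(H)$ be within $\Delta$ of a good energy $E_*$. Then
\begin{gather}
|\psi(x)|\le e^{C\mu^3q-\gamma\min(|x-a|,5Nq)},\qquad|h_{\pm1}|\le e^{-(N\gamma-C\mu^3)q},\label{psi}\\
\Big\|(\tilde H-E)\psi-\sum_{|i|\le1}h_i\delta_{a^i}\Big\|\le e^{-(2N\gamma-C\mu^3)q},\label{rest}\\
|h_1|\ge e^{-(N\gamma+C\mu)q}.\label{lower}
\end{gather}
\end{theorem}
\begin{proof}
\emph{Upper bounds.} At energies within $\Delta$ of $E_*$, all members of $\mathcal F$ have resolvents bounded by $e^{\tau^3}$. By \eqref{per} and \eqref{pert}, the conclusion of (R) holds for $\tilde H$ on boxes in $\cD$. Lemma \ref{max} ii) gives
\begin{equation}\label{Gup}
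|G(x,y)|\le e^{C\mu^3q-\gamma d(x,y)}.
\end{equation}
Here $d(x,y)\ge\min(|x-y|,\dist(x,\partial)+\dist(y,\partial))-C\ell$, where $\partial$ is the boundary of $B_{10Nq}(0)$. With \eqref{ker} this yields \eqref{psi} and \eqref{rest}. Since $\partial_EG=G^2$, it also yields $|\partial_Eh_1|\le e^{-(N\gamma-C\mu^3)q}$. As $c_0\gg\mu$, it is enough to prove \eqref{lower} at $E_*$. We work at this energy from now on.

\emph{One particle crosses the period.} Let $o=4r(N,N-1,\dots,1)$. For $1\le i\le N$ let $\Pi$ be the smallest box containing $B_r(c^{i-1}+o)$ and $B_r(c^i+o)$. In $\Pi$ the particles stay at mutual distance at least $2r$, and $\Pi\subset\cD$. All points of $\Pi$ are regular in $\Pi$, so its Green's function satisfies $|\tilde G_\Pi(x,y)|\le e^{C\mu^3q-\gamma|x-y|}$. Let $G^0$ be the Green's function of $\Pi$ for frequency $\alpha$ and $g=0$. By \eqref{pert},
\begin{equation}\label{free}
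|G^0(x,y)-\tilde G_\Pi(x,y)|\le e^{-\mu^2q-\gamma|x-y|}.
\end{equation}

We bound an entry of $G^0$ from below. Let $\epsilon'$ correspond to $\epsilon=\mu^3$ in \eqref{upper}. For small $\rho$ and $g$, the energy $E_*$ is within $\epsilon'/4$ of a sum $E_1+\dots+E_N$ with $E_l\in\Sigma$. By minimality of the rotation and compactness of $\Sigma$, within a bounded distance of any site there is a unit vector $\chi_l$ of bounded support with $\|(H-E_l)\chi_l\|\le\epsilon'/(10N)$. For $l\ne i$ place $\chi_l$ at the $l$-th coordinate of $c^{i-1}+o$, and let $\chi=\bigotimes_{l\ne i}\chi_l$. Let $m_\chi$ be its spectral measure for the $N-1$ free particles $l\neq i$ in $\Pi$. At least half of $m_\chi$ lies on energies $E'$ with $|E_*-E'-E_i|\le\epsilon'/2$.

Let $I$ be the $i$-th side of $\Pi$. For $n\le n'$ we have $|G_I(n,n')|=|\phi_-(n)\phi_+(n')/W|$, where $\phi_\pm$ are the Dirichlet solutions and $W$ is their Wronskian. Evaluate $W$ at $o_i$ and apply \eqref{upper} to $\phi_+$. For these $E'$ we obtain
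$$\max|G_I(n,n';E_*-E')|\ge c_\mu e^{-(\gamma+\mu^3)q},$$
the maximum being over $n\in\{o_i,o_i+1\}$ and $n'\in\{q+o_i,q+o_i+1\}$. On the other hand,
$$\|(G^0(\delta_n\otimes\chi))(n',\cdot)\|^2=\int|G_I(n,n';E_*-E')|^2\,dm_\chi(E').$$
So there are $y^{i-1}=c^{i-1}+o+O(1)$ and $x^i\in\Pi$, with $i$-th coordinate $q+o_i+O(1)$, such that
$$|G^0(y^{i-1},x^i)|\ge e^{-(\gamma+2\mu^3)q}.$$
Comparison with the upper bound shows that $|x^i-c^i-o|\le C\mu^3q$. Thus any path from $y^{i-1}$ to $x^i$ that leaves $\Pi$ has length at least $q+r$. The resolvent identity and \eqref{Gup} give
$$|G(y^{i-1},x^i)-\tilde G_\Pi(y^{i-1},x^i)|\le e^{C\mu^3q-\gamma(q+r)}.$$
Together with \eqref{free}, this proves
\begin{equation}\label{flight}
|G(y^{i-1},x^i)|\ge e^{-(\gamma+3\mu^3)q},\qquad1\le i\le N.
\end{equation}

\emph{All particles cross in turn.} The points just chosen, with $x^0=a$ and $y^N=a^1$, form a route. The variables with indices $0$ and $N$ do not occur in $G$. By \eqref{h1},
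$$\partial_0\partial_N\overline{h_1}=-G(y^0,x^N).$$
For $0<i<N$ we have $\partial_iG=-G(\partial_i\tilde H_{\cD})G$. So $\pm\partial_0\cdots\partial_N\overline{h_1}$ is a sum of at most $C$ products of $N$ Green's functions. Up to $C\mu q$, each product follows a polygon from $0$ to $q\one$ through points $c^i+l_iq\one$, $0<i<N$, in some order.

Such a polygon has length $Nq$ only if it is monotone in every coordinate. This forces all $l_i=0$ and the increasing order. The corresponding term is $\prod_iG(y^{i-1},x^i)$, and by \eqref{flight} its modulus is at least $e^{-N(\gamma+3\mu^3)q}$. Every other polygon has length at least $(N+2)q$, and by \eqref{Gup} contributes at most $e^{-(N+2)\gamma q+C\mu q}$. So the first term dominates, and (G2) gives \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $Hu=Eu$, $\|u\|=1$ and $u(a)\ne0$. By Lemma \ref{good}, Theorem \ref{hop} applies at all large scales \eqref{liou}. For $s\in\{0,\pm1\}$ put $\psi_s=\psi(\cdot-sq\one)$. Since $\langle u,(H-E)\psi_s\rangle=0$ and $\tilde H$ is periodic, \eqref{rest} gives
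\begin{equation}\label{three}
\Big|\sum_{|i|\le1}h_i\,\overline{u(a^{i+s})}\Big|\le e^{-(2N\gamma-C\mu^3)q}+|\langle u,(H-\tilde H)\psi_s\rangle|.
\end{equation}
By \eqref{per} and \eqref{psi}, the last term is at most $e^{C\mu^3q}/Q$.

i) Here $\beta_0>N\gamma$. Let $h=\max|h_{\pm1}|$. By \eqref{liou} and \eqref{lower}, the right side of \eqref{three} is $o(h)$. Since $u\in\ell^2$, we have $u(a^i)=o(1)$ for $i\ne0$. The case $s=0$ gives $h_0=o(h)$. The cases $s=\pm1$ then give $h_{\mp1}=o(h)$, which is absurd. So $H$ has no eigenvalues. By Lemma \ref{nonres} its spectrum is purely singular continuous.

ii) Here $\beta_0=\beta$. Suppose $|u(x)|\le C_ue^{-\nu'|x|}$ with $\nu'=\gamma-\beta/N+C'\mu\le\gamma$. By \eqref{psi}, $|h_{\pm1}|\le1/Q$. The case $s=0$ then gives $|h_0|\le e^{C\mu^3q}/Q$. For $s=-1$, the last term in \eqref{three} is at most $Q^{-1}e^{C\mu^3q-N\nu'q}$. Hence
$$|h_1||u(a)|\le Q^{-1}e^{C\mu^3q-N\nu'q}+e^{-(2N\gamma-C\mu^3)q}.$$
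By \eqref{liou} this contradicts \eqref{lower} if $C'=C'(N,\lambda)$ is large enough.
\end{proof}

\section{Proof of the corollary}\label{S7}

By \eqref{upper}, for small $\rho$ the one-particle operator with potential $v$ has Lyapunov exponent less than $\beta$ on its spectrum. For a sampling function of bounded variation and almost every $\theta$, there are no eigenvalues where the exponent is less than $\beta$ \cite{JK}; see also \cite{AYZ}. At $g=0$, the spectral measure of each $\delta_x$ is a convolution of one-particle spectral measures, so it is continuous. It is singular by the first part of Lemma \ref{nonres}.

For $g>0$ apply Theorem \ref{T1} and Fubini's theorem in $\theta$; the bounds on $j$ and $g$ in its proof do not depend on $\theta$. For $\kappa=0$ the operator commutes with permutations of the particles. So both conclusions pass to the symmetric and antisymmetric subspaces. \qed

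\appendix
\section{The initial scale}

\begin{lemma}\label{init}
Let $\epsilon>0$ be small. There are deterministic $\ell_0(j)\to\infty$ such that $[\ell_0,5\ell_0]$ contains a denominator, $q_j^2\le\ln^3\ell_0$, and the following holds. Almost surely, for large $j$, $\rho=e^{-q_j^2}$ and all small $g\ge0$, the statement $\cP(n,\ell_0,\gamma-5\epsilon,\epsilon\ell_0)$ holds for every $n\le N$.
\end{lemma}
\begin{proof}
Write $b=q_j$. By \cite[Lemma 4]{BJ}, if $M>C\epsilon^{-2}b$, then $M^{-1}\ln\|A_M(\theta,E)\|$ is within $\epsilon$ of its mean outside a set of $\theta$ of measure $e^{-cb}$. Here $c=c(\epsilon,\lambda)>0$ and $|E|\le C_1$. Take the least such $M$. The mean is at least $L(E)$. So the set
$$\Theta=\{\theta:\|A_M(\theta,E)\|_{HS}<e^{(L(E)-\epsilon)M}\}$$
has measure at most $e^{-cb}$. It is a sublevel set of a trigonometric polynomial of degree $2M$, so it consists of at most $2M$ arcs.

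Let $q'$ be the largest denominator not exceeding $e^{cb/2}$, let $Q'$ be the next one, and put $\ell_0=\lfloor Q'/4\rfloor$. For large $j$ the first two claims hold, and $\eta=\eta(\ell_0)\le e^{-b^2}$.

Let $\Lambda\subset\Z$ be an $\ell_0$-box and $z=E\pm i\eta$. Call $x\in\Lambda$ bad if it is within $M$ of an end of $\Lambda$, or if $\theta+(x-\lfloor M/2\rfloor)\alpha\in\Theta$. The entries of $A_M$ are Dirichlet determinants. So for any other $x$, Cramer's rule and \eqref{upper} give an interval $I\subset\Lambda$, with ends at distance at least $M/2-2$ from $x$, on which the almost Mathieu Green's function satisfies
$$|G_I(y,y';E)|\le C_\epsilon e^{2\epsilon M-\gamma|y-y'|}.$$
By \eqref{pert} this bound survives the addition of $\rho w\mp i\eta$. By \eqref{reg}, $x$ is $(\gamma-5\epsilon)$-regular.

By Lemma \ref{hits}, the bad points lie in $2M+2$ intervals of length at most $M+2Q'e^{-cb/2}$. Lemma \ref{max} ii), with $D=\lceil\ell_0^{1/2}\rceil$, gives
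$$|G_\Lambda(x,y)|\le e^{o(\ell_0)-(\gamma-5\epsilon)|x-y|}.$$
For $|E|\ge C_1$ this holds by the Neumann series. The maximum principle extends it from $|\Im z|=\eta$ to $|\Im z|\ge\eta$, which settles $n=1$. For $g=0$ and $n\le N$, apply Lemma \ref{cons} i) repeatedly. For small $g>0$, apply \eqref{pert}.
\end{proof}

\end{document}
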